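\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Fourier uniqueness pairs:\\ densities, higher dimensions, and the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kulikov, Nazarov and Sodin located the threshold between Fourier uniqueness and non-uniqueness pairs on the line in terms of the gaps of the two sets. We replace the gaps by densities, which may be different on the four half-lines, and we find the sharp constant in every dimension. At the critical density of Radchenko and Viazovska, we show that for regular $\eps$ the condition $|\lambda_{n+1}^2-\lambda_n^2|\le 1-\eps(n)$ at infinity forces uniqueness if and only if $\sum\eps(n)=\infty$.
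\end{abstract}

\section{Introduction and main results}

\subsection{Uniqueness and non-uniqueness pairs}

Put $\widehat f(\xi)=\int_{\R^d}f(x)e^{-2\pi i x\cdot\xi}\,dx$. Two sets $\Lambda,M\subset\R^d$ form a \emph{uniqueness pair} ({\sf UP}) if $f=0$ is the only Schwartz function with $f|_\Lambda=0$ and $\widehat f|_M=0$. Otherwise they form a \emph{non-uniqueness pair} ({\sf NUP}). Throughout, $1<p,q<\infty$ and $\frac1p+\frac1q=1$.

Our starting point is the main theorem of Kulikov, Nazarov and Sodin~\cite{KNS}. Let $\Lambda=(\lambda_j)_{j\in\Z}$ and $M=(\mu_j)_{j\in\Z}$ increase from $-\infty$ to $+\infty$, and consider the normalized gaps
\[
|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j),\qquad |\mu_j|^{q-1}(\mu_{j+1}-\mu_j),\qquad |j|\to\infty .
\]
If both upper limits are less than $\frac12$, then $(\Lambda,M)$ is a {\sf UP}. If both lower limits exceed $\frac12$, it is a {\sf NUP}. This leaves three questions. Is it enough that the gaps be small on average? What is the threshold in $\R^d$? What happens when the normalized gaps tend to $\frac12$?

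\subsection{Densities instead of gaps}

\begin{definition}[{\sf densities}]
The lower uniform densities and the ordinary densities of $\Lambda\subset\R$ at $\pm\infty$, of order $p$, are respectively
\[
\sup_{T>0}\ \liminf_{x\to\pm\infty}\frac{\#\bigl(\Lambda\cap[x,x+T|x|^{1-p})\bigr)}{T}
\qquad\text{and}\qquad
\lim_{R\to\infty}\frac{p\,\#\{\lambda\in\Lambda\colon 0<\pm\lambda<R\}}{R^p},
\]
the latter provided that the limits exist.
\end{definition}

For $\{\pm(pn/l)^{1/p}\}_{n\ge1}$ all these densities equal $l$. Densities of $\Lambda$ are always of order $p$, and those of $M$ are of order $q$.

\begin{theorem}\label{T1}
Let $l_\pm$ and $m_\pm$ be positive numbers, and let
\[
D=\bigl(l_+^{1-q}+l_-^{1-q}\bigr)^{-1/q}\,\bigl(m_+^{1-p}+m_-^{1-p}\bigr)^{-1/p}.
\]

\noindent{\rm(i)} If $D>1$ and the lower uniform densities of $\Lambda$ and $M$ at $\pm\infty$ are at least $l_\pm$ and $m_\pm$, then $(\Lambda,M)$ is a {\sf UP}.

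\noindent{\rm(ii)} If $D<1$ and $\Lambda$ and $M$ are contained in sets of ordinary densities $l_\pm$ and $m_\pm$, then $(\Lambda,M)$ is a {\sf NUP}.
\end{theorem}

Neither part assumes any separation. When all four densities equal $2$ we have $D=1$, so Theorem~\ref{T1} contains the theorem quoted above.

\medskip\noindent{\bf Example.}
Let $p=q=2$. The threshold is then $(l_+^{-1}+l_-^{-1})(m_+^{-1}+m_-^{-1})=1$. Any sets of distinct points $\pm\sqrt{an+O(1)}$ with $a<1$ form a {\sf UP}, whatever the size of the $O(1)$. Density $\frac32$ on the negative half-lines, which is below the critical value $2$, suffices for uniqueness if the density on the positive half-lines exceeds $3$, and $3$ cannot be lowered.

\subsection{Higher dimensions}

\begin{theorem}\label{T2}
Let $d\ge1$ and $a,b>0$. Consider sets $\Lambda,M\subset\R^d$ such that
\begin{equation}\label{cover}
\limsup_{|x|\to\infty}|x|^{p-1}\operatorname{dist}(x,\Lambda)\le a,\qquad
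\limsup_{|\xi|\to\infty}|\xi|^{q-1}\operatorname{dist}(\xi,M)\le b .
\end{equation}

\noindent{\rm(i)} If $a^{1/p}b^{1/q}<\frac14$, then every such pair is a {\sf UP}.

\noindent{\rm(ii)} If $a^{1/p}b^{1/q}>\frac14$, then some such pair of discrete sets is a {\sf NUP}.
\end{theorem}

\subsection{The critical case}

Now let $d=1$ and $p=q=2$. The model critical set is $\{\pm\sqrt n\}$, studied by Radchenko and Viazovska~\cite{RV}.

\begin{definition}[{\sf margins}]
A positive function $\eps(t)$, defined for large $t$, is regular if $\eps(t)$ is non-increasing and $t^{5/4}\eps(t)$ is non-decreasing. A sequence increasing from $-\infty$ to $+\infty$ has margin $\eps$ if
\[
\lambda'^2-\lambda^2\le 1-\eps(\lambda^2)
\]
for all but finitely many pairs of its consecutive points $\lambda,\lambda'$, where $|\lambda|<|\lambda'|$.
\end{definition}

The theorem of~\cite{KNS} treats constant $\eps$.

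\begin{theorem}\label{T3}
Let $\eps$ be regular. Every pair of sequences with margin $\eps$ is a {\sf UP} if and only if $\sum_n\eps(n)=\infty$.
\end{theorem}

Divergence of the series means that the margin forces an unbounded excess of points over $\{\pm\sqrt n\}$. The necessity comes from the next result, which also allows an unbounded deficit.

\begin{theorem}\label{T4}
Let $h\ge1$ be a smooth function with $h^{(j)}(t)=O(t^{\delta-j})$ as $t\to\infty$, for all $j\ge0$ and $\delta>0$. Let $0<\lambda_1<\lambda_2<\dots$, with $\lambda_n^2=n+h(n)$ for large $n$. Then there is a non-zero Schwartz function $f=\widehat f$ that vanishes at all the points $\pm\lambda_n$.
\end{theorem}

\section{Corollaries and related work}

\subsection{Slow perturbations of the square roots}

\begin{corollary}
Let $g$ be $\log$, $\log\log$, or any further iterate of the logarithm. Let $c\in\R$ and $\Lambda=M=\{\pm\sqrt{n+cg(n)}\}_{n\ge n_0}$, where $n_0\ge1$ is large enough for the roots to be positive and increasing. Then $(\Lambda,M)$ is a {\sf UP} if and only if $c<0$.
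\end{corollary}

\noindent{\em Proof:}
For $c<0$ apply Theorem~\ref{T3} with $\eps=|c|g'/2$, and for $c>0$ apply Theorem~\ref{T4}. For $c=0$ use the function $b_0^+$ of \cite[Proposition~1]{RV}. \hfill$\Box$

\subsection{Ordinary density does not give uniqueness}

The uniform density in Theorem~\ref{T1}(i) cannot be replaced by the ordinary one, as a classical example shows. Take non-zero $\chi,\widehat g\in C_0^\infty(-\frac14,\frac14)$ and put $f(x)=g(x)\sum_n\chi(x-n)$. Both $f$ and $\widehat f$ vanish on $\Z+[\frac14,\frac34]$, and this set contains sequences of arbitrarily large ordinary density.

\subsection{Related work}

The analytic study of discrete uniqueness pairs was begun by Ramos and Sousa~\cite{RS1}. In~\cite{KNS} it is remarked that non-uniqueness holds for separated sets whose four ordinary densities are all below $2$. Adve~\cite{A} proved uniqueness and non-uniqueness results in $\R^d$ for sufficiently dense and sufficiently sparse sets, without identifying the threshold.

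At the critical density, the closest work is that of Lysen~\cite{L1}. For all $p$, and for much more asymmetric pairs, it proves uniqueness when \emph{every} gap, including those near the origin, obeys a critical bound. This extends the uniformly supercritical case of~\cite{KNS}, where the margin is of order $1/n$. When finitely many gaps are exempt, both papers obtain only a finite-dimensional space of solutions at the critical density. Ramos and Sousa~\cite{RS2} treated small perturbations of the nodes $\sqrt n$ that decay like a power. For other recent developments see \cite{BS,JPR,L2}.

Several ideas below are borrowed. From~\cite{KNS} we take the plan of first proving Gelfand--Shilov decay and then ruling it out, the use of the Wirtinger inequality, and the use of Levin's theorem to build interpolating functions. Our Fredholm argument is a version of their iteration. Weak limits of sampling sets are Beurling's device, and limits with multiplicities appear in~\cite{GRS}. The inequality of Section~\ref{S:carl} is in the spirit of the convexity estimates of Escauriaza, Kenig, Ponce and Vega~\cite{EKPV}. The way it is used for Theorem~\ref{T3} resembles the Froese--Herbst proof of the absence of embedded eigenvalues~\cite{FH}.

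\subsection{What is not proved here}

Our uniqueness results concern Schwartz functions, while the one in~\cite{KNS} also holds in a Sobolev space. We treat the critical case only for $p=q=2$. We also do not know whether the reverse inequalities $\lambda'^2-\lambda^2\ge1+\eps(\lambda^2)$ with $\sum\eps(n)=\infty$ always give a {\sf NUP}. Theorem~\ref{T4} confirms this for smooth, slowly growing perturbations.

\section{Uniqueness pairs}

In this section we prove the first parts of Theorems~\ref{T1} and~\ref{T2}. Let $K,L\subset\R^d$ be compact convex sets with the origin in their interiors, and let $|\cdot|_K$, $|\cdot|_L$ be their gauges. Put
\[
\phi(x)=|x|_K^p,\quad \psi(\xi)=|\xi|_L^q,\quad r(x)=|x|_K^{p-1},\quad H(y)=2\pi\max_{\xi\in L}(-y\cdot\xi).
\]
Note that $r(x)^q=\phi(x)$.

\subsection{A local sampling property}

\begin{definition}[{\sf control}]\label{D:control}
The set $\Lambda$ controls $(K,L,p)$ if there are $\sigma>1$, $\nu\ge0$ and $T,R_0,c_0>0$ with the following property. Let $|x|\ge R_0$, $r=r(x)$ and $B=\{z\in\C^d\colon|z-x|<T/r\}$. Suppose that $G$ is entire, $u\in C^\nu(\R^d)$, and
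\[
|G(z)|\le e^{\sigma rH(\Im z)}\ \text{ in }B,\qquad |\partial^\alpha u|\le c_0r^{|\alpha|}\ \text{ in }B\cap\R^d\quad(|\alpha|\le\nu).
\]
If $G+u$ vanishes on $\Lambda\cap B$, then $|G(x)|\le\frac12$.
\end{definition}

\begin{proposition}\label{P1}
If $\Lambda$ controls $(K,L,p)$ and $M$ controls $(L,-K,q)$, then $(\Lambda,M)$ is a {\sf UP}.
\end{proposition}

The hypotheses are symmetric under $f\mapsto\widehat f$, so each estimate that we prove for $f$ has a counterpart for $\widehat f$. We first check that the proposition applies.

\begin{claim}\label{C1}
In the notation of Theorem~\ref{T1}, there are intervals $K=[-x_-,x_+]$ and $L=[-\xi_-,\xi_+]$ such that
$l_\pm=D|L|x_\pm^{1-p}$ and $m_\pm=D|K|\xi_\pm^{1-q}$.
\end{claim}

\noindent{\em Proof:}
Since $D$ is homogeneous of degree one in the densities, we may assume that $D=1$. Put $x_\pm=l_\pm^{1-q}$ and $\xi_\pm=(|K|/m_\pm)^{p-1}$. Then $|L|=D^{-p}=1$, and the equalities follow. \hfill$\Box$

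\begin{lemma}
Under the hypotheses of Theorem~\ref{T1}(i) or Theorem~\ref{T2}(i), those of Proposition~\ref{P1} hold for suitable $K$ and $L$.
\end{lemma}

\noindent{\em Proof:}
For Theorem~\ref{T1} take the intervals of Claim~\ref{C1}. For Theorem~\ref{T2} let $K$ and $L$ be the balls of radii $1$ and $s$, where $as<\frac14$ and $bs^{1-q}<\frac14$. We treat $\Lambda$; the argument for $M$ is the same.

Fix $\sigma$ and $\nu$, to be specified below. Suppose that the property fails with $T=R_0=1/c_0=n$ for every $n$, at points $x_n$. Rescale by $z\mapsto x_n+z/r(x_n)$ and pass to a subsequence. Then the functions $G_n+u_n$ converge in $C^\nu_{\rm loc}(\R^d)$ to an entire function $G$ with
\[
|G(z)|\le e^{\sigma H(\Im z)},\qquad |G(0)|\ge\tfrac12 .
\]
They vanish at the points of $\Gamma_n=r(x_n)(\Lambda-x_n)$ of modulus less than $n$.

In the case of Theorem~\ref{T1}, take $1<\sigma<D$. We may assume that the $x_n$ have the same sign. The density assumption gives $\ell>0$ and an integer $k>\sigma|L|\ell$ such that each fixed interval $[j\ell,(j+1)\ell)$ contains at least $k$ points of $\Gamma_n$ for large $n$. Take $\nu\ge2k$ for both choices of sign. Select $k$ points in each interval and pass to a subsequence along which all of them converge. At most $2k$ of them have the same limit. By taking divided differences, we see that the limits are zeros of $G$ with the corresponding multiplicities. Hence $G$ has at least $2kR/\ell-2k$ zeros in $[-R,R]$, and Jensen's formula gives
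\[
\frac{2kR}\ell-O(\log R)\le\frac\sigma{2\pi}\int_0^{2\pi}H(R\sin\theta)\,d\theta=2\sigma|L|R .
\]
This is false for large $R$.

In the case of Theorem~\ref{T2}, take $\nu=0$ and $\sigma>1$ with $\sigma as<\frac14$. The function $G$ is bounded on $\R^d$, its spectrum lies in the ball of radius $\rho=\sigma s$, and every point of $\R^d$ is within distance $a$ of a real zero of $G$. Beurling's theorem (see~\cite{OU}) states that if a bounded function has spectrum in a ball of radius $\rho$ centred at $0$, and every point is within distance $a<1/(4\rho)$ of a set $\Gamma$, then $\sup_{\R^d}|G|\le(\cos2\pi\rho a)^{-1}\sup_\Gamma|G|$. Hence $G=0$, a contradiction. \hfill$\Box$

\subsection{From a factor $\frac12$ to an exponential gain}

Fix $\sigma_1>1$ smaller than the constants $\sigma$ of both $\Lambda$ and $M$.

\begin{lemma}\label{L:gain}
For every sufficiently small $\delta>0$ there are $c,C>0$ with the following property. Let $|x_0|$ be large and $r=r(x_0)$. Suppose that $G$ is entire and $|G(z)|\le e^{\sigma_1rH(\Im z)}$ in
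\[
\mathcal D=\{z\colon|\Re z-x_0|\le\delta|x_0|,\ |\Im z|\le\delta|x_0|\}.
\]
Suppose also that $u\in C^\nu(\R^d)$ and that $G+u$ vanishes on $\Lambda$. Then
\[
|G(x_0)|\le e^{-c\phi(x_0)}+C\max_{|\alpha|\le\nu}\,\sup_{x\in\R^d}\ r^{-|\alpha|}|\partial^\alpha u(x)|\prod_{j=1}^d\bigl(1+r|x_j-x_{0,j}|\bigr)^{-2}.
\]
\end{lemma}

\noindent{\em Proof:}
Fix $\sigma_2\in(\sigma_1,\sigma)$, and let $\delta$ be so small that $\sigma_2r\le\sigma r(x)$ for $x\in\mathcal D\cap\R^d$. Put $w=r(z-x_0)$ and $\rho=\delta r|x_0|\asymp\delta\phi(x_0)$, and consider the multiplier
\[
\mu(z)=e^{-\eta\, w\cdot w/\rho}\prod_{j=1}^d\Bigl(\frac{\sin\eta w_j}{\eta w_j}\Bigr)^2 .
\]
Here $\eta>0$ is so small that $(2+2\sqrt d)\eta|y|\le(\sigma_2-\sigma_1)H(y)$ for all $y$. Then in $\mathcal D$
\begin{equation}\label{mult}
|G\mu|\,e^{-\sigma_2H(\Im w)}\le\exp\bigl(-\eta|\Re w|^2/\rho-\eta|\Im w|\bigr).
\end{equation}
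Let $N$ be the maximum of the left-hand side over $\mathcal D$. Since $|G(x_0)|\le N$, we may assume that $N>e^{-\eta\rho/4}$.

By~\eqref{mult}, the maximum is not attained on $\partial\mathcal D$. If it is attained at $x+iy$ with $y\ne0$, apply the maximum principle to the subharmonic function
\[
\zeta\mapsto\log|(G\mu)(x+\zeta y)|-\sigma_2rH(y)\Im\zeta
\]
on the set $\{\Im\zeta\ge0,\ x+\zeta y\in\mathcal D\}$. It shows that the maximum is also attained at a real point $x_1$. By~\eqref{mult}, $|x_1-x_0|\le\delta|x_0|/2$.

Now apply Definition~\ref{D:control} at $x_1$ to $G\mu/N$ and $u\mu/N$. The first function has modulus $1$ at $x_1$, so the bound on the second must fail: $|\partial^\alpha(u\mu)|>c_0r(x_1)^{|\alpha|}N$ somewhere, for some $|\alpha|\le\nu$. It remains to note that $|\partial^\beta\mu|\le Cr^{|\beta|}\prod_j(1+|w_j|)^{-2}$ on $\R^d$. \hfill$\Box$

\subsection{From rapid decay to Gelfand--Shilov decay}

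Let $f$ be a Schwartz function with $f|_\Lambda=0$ and $\widehat f|_M=0$, normalized so that $\|f\|_1,\|\widehat f\|_1\le1$. Put $\tau=\sigma_1$ and
\[
f_n=\int_{\tau^n\le\phi<\tau^{n+1}}|f|^2,\qquad g_n=\int_{\tau^n\le\psi<\tau^{n+1}}|\widehat f|^2 .
\]
For large $n$ write $f=G+u$, where $\widehat G$ is the restriction of $\widehat f$ to $\{\psi<\tau^{n+1}\}$. If $\tau^n\le\phi(x_0)<\tau^{n+1}$, then the spectrum of $G$ lies in $\sigma_1r(x_0)L$, so Lemma~\ref{L:gain} applies. Moreover, $r(x_0)\asymp r_n:=\tau^{n/q}$. The Sobolev inequality on cubes of side $1/r_n$ gives
\[
|f(x_0)|^2\le Ce^{-c\tau^n}+C\sum_{|\beta|\le\nu+d}r_n^{-2|\beta|}\int_{\R^d}|\partial^\beta u(x)|^2\,\frac{r_n^d\,dx}{\prod_j(1+r_n|x_j-x_{0,j}|)^4}.
\]
Integrating in $x_0$ and using Plancherel's theorem, we get
\[
f_n\le Ce^{-c\tau^n}+C\sum_{j\ge1}\tau^{2(\nu+d)j}g_{n+j}.
\]
The same holds with $f_n$ and $g_n$ interchanged. Choose $k$ so large that $C\sum_{j\ge1}\tau^{(2\nu+2d-k)j}\le\frac12$, and let $b_n=\sup_{j\ge n}\tau^{kj}(f_j+g_j)$. This is finite because $f$ is a Schwartz function. For large $n$ we obtain
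\[
b_n\le C\sup_{j\ge n}\tau^{kj}e^{-c\tau^j}+\tfrac12b_n,
\]
and therefore $f_n+g_n\le Ce^{-c\tau^n/2}$. Since $f$ and $\widehat f$ are Lipschitz, it follows that for some $t>0$
\begin{equation}\label{GS}
|f|\le C_te^{-t\phi},\qquad|\widehat f|\le C_te^{-t\psi}.
\end{equation}
In particular, $f$ is entire, of order at most $p$ and finite type.

\subsection{A three lines argument}

Let $t_0$ be the supremum of those $t$ for which \eqref{GS} holds. If $t_0=\infty$, then the restriction of $f$ to any real line through the origin extends to an entire function whose indicator of order $p$ takes the value $-\infty$. Such a function vanishes identically \cite[Ch.~I]{Levin}, so $f=0$. It remains to exclude the case $t_0<\infty$.

Let $t_0/2<t<t_0$, let $|x_0|$ be large, and put $r=r(x_0)$. Consider any $Y\in\R^d$ with $H(Y)=tqr^{q-1}$, so that $|Y|\asymp t_0|x_0|$ and $rH(Y)=tq\phi(x_0)$. The function $s\mapsto H(Y)s-ts^q$ is maximal at $s=r$. Hence
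\[
-2\pi Y\cdot\xi-t\psi(\xi)\le rH(Y)-t\phi(x_0),\qquad\xi\in\R^d .
\]
Since $\widehat fe^{t\psi}$ is integrable, Fourier inversion gives, after increasing $C_t$,
\[
|f(x+iY)|\le C_te^{rH(Y)-t\phi(x_0)},\qquad x\in\R^d .
\]
Let $v$ be a subgradient of $\phi$ at $x_0$, so that $|v|\le C|x_0|^{p-1}$, and put
\[
G(z)=C_t^{-1}f(z)\exp\bigl(t\phi(x_0)+tv\cdot(z-x_0)\bigr).
\]
By the convexity of $\phi$, we have $|G|\le1$ on $\R^d$. For real $x$, the function $\log|G(x+\zeta Y)|$ is therefore bounded, on both lines $\Im\zeta=0$ and $\Im\zeta=1$, by
\[
\Im\zeta\,\bigl(rH(Y)+tv\cdot(x-x_0)+t(v\cdot Y)\Re\zeta\bigr).
\]
This function is harmonic. The difference of the two is at most $O(1+|\zeta|)$ in the strip, so by the Phragm\'en--Lindel\"of principle the bound holds throughout the strip. Taking $\zeta=is$ with $0\le s\le1$, and $|x-x_0|\le\delta|x_0|$, we get
\[
\log|G(x+isY)|\le s\bigl(rH(Y)+C\delta t\phi(x_0)\bigr)\le(1+C\delta)\,rH(sY).
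\]
The direction of $Y$ is arbitrary. Thus Lemma~\ref{L:gain} applies with $u=0$ and with a small $\delta$ that depends on $t_0$ but not on $t$ or $x_0$. It gives $|f(x_0)|\le C_te^{-(t+c)\phi(x_0)}$, with $c>0$ independent of $t$. The same holds for $\widehat f$. For $t>t_0-c$ this contradicts the definition of $t_0$, and Proposition~\ref{P1} is proved. \hfill$\Box$

\section{Non-uniqueness pairs}

We turn to Theorem~\ref{T1}(ii). Take $K$ and $L$ from Claim~\ref{C1}, keep the notation $\phi,\psi,r,H$, and fix $D<\sigma<\sigma_1<1$. Enlarge $\Lambda$ and $M$ to sets $\Lambda'$ and $M'$ of ordinary densities $l'_\pm=\sigma|L|x_\pm^{1-p}$ and $m'_\pm=\sigma|K|\xi_\pm^{1-q}$. Then $\Lambda'\setminus\Lambda$ is infinite.

\subsection{A generating function}

Write $z=x+iy=Re^{i\theta}$. We say that an entire function $S$ has \emph{regular growth $k$} if its zeros lie on finitely many rays from the origin, $\log|S(z)|\le(k(\theta)+o(1))R^p$ uniformly in $\theta$, and equality holds uniformly in closed angles that avoid these rays. We use two classical facts from \cite[Ch.~I, II]{Levin}.

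First, let $N>p$ be an odd integer. If a positive sequence has ordinary density $l$, then $\prod(1-z^N/\lambda^N)$ has regular growth, given by the $2\pi/N$-periodic function that equals
\begin{equation}\label{canon}
\frac{\pi l}p\Bigl(\cot\frac{\pi p}N\,\cos p\theta+\sin p|\theta|\Bigr),\qquad|\theta|\le\frac\pi N .
\end{equation}

Second, call $A\cos p\theta+B\sin p\theta$ a \emph{sinusoid}. Let $k_0$ be a continuous $2\pi$-periodic piecewise sinusoid whose derivative jumps upwards at each of its finitely many corners. Then some entire function has regular growth $k_0$, with zeros only on the rays of the corners. A proof is also given in \cite[Theorem~L]{KNS}.

\begin{lemma}\label{L:S}
For every sufficiently small $t>0$ there is an entire function $S$ of regular growth $k$ whose real zeros are simple and form the set $\Lambda'$, such that the following holds. Near the half-line $\R_\pm$,
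\begin{equation}\label{kloc}
k(\theta)=-tx_\pm^{-p}\cos p\vartheta+\frac\sigma p\,x_\pm^{1-p}H(\sin p\vartheta),
\end{equation}
where $\vartheta$ is the angle with $\R_\pm$, taken with the sign of $y$. For all $z\ne0$,
\begin{equation}\label{kglob}
k(\theta)R^p<\Psi(y):=\sup_\xi\bigl(-2\pi y\xi-t\psi(\xi)/\sigma_1\bigr).
\end{equation}
\end{lemma}

\noindent{\em Proof:}
Let $S_\pm$ be the products above for the positive parts of $\pm\Lambda'$. We take $S(z)=S_+(z)S_-(-z)S_0(z)$, with an extra factor $z$ if $0\in\Lambda'$. The function $H(s)-\pi|L||s|$ is linear. Hence, by~\eqref{canon}, condition~\eqref{kloc} requires only that the growth $k_0$ of $S_0$ be a prescribed sinusoid near $0$ and another one near $\pi$.

Start with a continuous piecewise sinusoid that meets this requirement, has its corners at small fixed positive angles from the real axis, and vanishes outside them. For each corner $\theta_j$, add a large multiple of the function that equals $\sin p|\theta-\theta_j|$ on the arc of length $\pi/p$ starting at $\theta_j$ and directed away from the nearest real half-line, and that vanishes elsewhere. These arcs avoid $0$ and $\pi$ because $p>1$. Now all jumps of the derivative are upwards, so $S_0$ exists. The resulting $k$ is bounded uniformly for $0<t\le1$, and \eqref{kloc} holds in angles independent of $t$.

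In these angles,
\[
k(\theta)R^p=-(1+O(\vartheta^2))\,t\phi(x)+(1+O(\vartheta^2))\,\sigma r(x)H(y).
\]
On the other hand, testing the supremum on $\sigma_1r(x)L$ gives
\[
\Psi(y)\ge-\sigma_1^{q-1}t\phi(x)+\sigma_1r(x)H(y).
\]
So \eqref{kglob} holds for $|\vartheta|\le\vartheta_0$, with $\vartheta_0$ independent of $t$. In the remaining directions it holds for small $t$, because $\Psi(y)\ge ct^{1-p}|y|^p$. \hfill$\Box$

\subsection{An interpolation operator}

Fix $t$ so small that the lemma and its counterpart for $M'$ apply, and fix $t<t_1<t/\sigma_1$. Let $\mathcal Y$ and $\mathcal Y'$ be the Banach spaces of continuous functions with the norms
\[
\|ve^{t_1\phi}\|_\infty+\|\widehat ve^{t\psi/2}\|_\infty
\qquad\text{and}\qquad
\|ve^{t\phi/2}\|_\infty+\|\widehat ve^{t_1\psi}\|_\infty .
\]
Both consist of Schwartz functions. Let $\mathcal Z$ be the Banach space of entire functions with $|F(z)|\le Ce^{(k(\theta)+\eta)R^p}$. We take $\eta>0$ so small that $(k+2\eta)R^p\le\Psi(y)$ and that the elements of $\mathcal Z$ are $O(e^{-3t\phi/4})$ on $\R$. For $F\in\mathcal Z$, shifting the line of integration gives
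\begin{equation}\label{shift}
|\widehat F(\xi)|\le C\|F\|_{\mathcal Z}\,\inf_ye^{\Psi(y)+2\pi y\xi}=C\|F\|_{\mathcal Z}\,e^{-t\psi(\xi)/\sigma_1}.
\end{equation}
By the Arzel\`a--Ascoli theorem, $\mathcal Z$ is compactly embedded in $\mathcal Y'$.

\begin{lemma}\label{L:E}
There is a bounded linear operator $E\colon\mathcal Y\to\mathcal Z$ such that $Ev=v$ on $\Lambda'$.
\end{lemma}

\noindent{\em Proof:}
Let $\|v\|_{\mathcal Y}\le1$. Then $v$ is entire and $|v(z)|\le Ce^{C|y|^p}$. Fix $t<t_3<t_2<t_1$, and let $\Sigma=\{|y|<\gamma(1+|x|)\}$ with a small $\gamma>0$. The Phragm\'en--Lindel\"of principle in the angles $0\le\pm\vartheta\le\pi/(2p)$ gives
\[
\log|v|\le C+\bigl(-t_1x_\pm^{-p}\cos p\vartheta+C\sin p|\vartheta|\bigr)R^p .
\]
Hence $|v|\le Ce^{-t_2\phi(x)}\le C'e^{k(\theta)R^p}$ in $\overline\Sigma$. Also $S$ has no non-real zeros in $\overline\Sigma$, and $|S|\ge ce^{-t_3\phi(x)}$ on $\partial\Sigma$ by~\eqref{kloc}. Put
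\[
Ev(z)=v(z)\mathbf 1_\Sigma(z)-\frac{S(z)}{2\pi i}\int_{\partial\Sigma}\frac{v(\zeta)}{S(\zeta)}\,\frac{d\zeta}{\zeta-z},\qquad z\notin\partial\Sigma .
\]
By Cauchy's theorem, the right-hand side does not change when $\gamma$ is halved. Each $z$ is at distance at least $c$ from one of the two contours. Therefore $Ev$ is entire, and its norm in $\mathcal Z$ is bounded. At the real zeros of $S$ it equals $v$. \hfill$\Box$

\subsection{Completing the proof of Theorem~\ref{T1}(ii)}

The same construction on the Fourier side gives a compact operator $E'\colon\mathcal Y'\to\mathcal Y$ with $\widehat{E'u}=\widehat u$ on $M'$. Since $EE'$ is compact on $\mathcal Y'$, the range of $I-EE'$ has finite codimension. So it contains a non-trivial finite linear combination $s$ of the functions $S(z)/(z-\lambda)$, $\lambda\in\Lambda'\setminus\Lambda$. Let $u-EE'u=s$ and $f=u-E'u$. Then $\widehat f=0$ on $M'$ and $f=s$ on $\Lambda'$. Thus $f$ vanishes on $\Lambda$, but not on all of $\Lambda'$. \hfill$\Box$

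\subsection{Proof of Theorem~\ref{T2}(ii)}

After a dilation we may assume that $a=b>\frac14$. Choose $\sigma$ with $1/(4a)<\sigma<1$. Let $K=L=[-1,1]$, and let $\Lambda',M'\subset\R\setminus\{0\}$ be symmetric sets of density $2\sigma$ that contain, respectively,
\[
\lambda_n=(2apn)^{1/p}\qquad\text{and}\qquad\mu_n=(2aqn)^{1/q},\qquad n\ge1 .
\]
We can take $S$ even: choose $k_0$ to be $\pi$-periodic and $S_0(z)=S_1(z)S_1(-z)$, where $S_1$ has growth $k_0/2$. Then $E$ preserves even functions.

Now let $\mathcal Y$ and $\mathcal Y'$ consist of radial functions on $\R^d$. Lemma~\ref{L:E} applies to the restriction of $v\in\mathcal Y$ to a coordinate axis. An even $F\in\mathcal Z$ defines the radial entire function $F(\zeta)$, where $\zeta^2=z\cdot z$ and $z=x+iy\in\C^d$. From $\Re\zeta^2=|x|^2-|y|^2$ and $\Im\zeta^2=2x\cdot y$ we get $|\Im\zeta|\le|y|$ and $|\zeta|\ge|x|-|y|$. Hence
\[
|F(\zeta)|\le C\exp\bigl(\Psi(|y|)-\eta(|x|-|y|)_+^p\bigr).
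\]
So \eqref{shift} holds in $\R^d$ with an extra polynomial factor, which does not affect the compactness. Repeating the last argument with the functions $S(z)/(z^2-\lambda^2)$, we obtain a radial $f\ne0$ such that $f$ vanishes on the spheres of radii $\lambda_n$ and $\widehat f$ vanishes on those of radii $\mu_n$. Sufficiently fine finite subsets of these spheres form discrete sets that satisfy~\eqref{cover}. \hfill$\Box$

\section{A Carleman inequality}\label{S:carl}

From now on $d=1$, $p=q=2$ and $\hbar=1/(2\pi)$. For a gap $(\lambda,\lambda')$ of $\Lambda$ or $M$, put $\Delta=|\lambda'^2-\lambda^2|$. We assume that $R$ and the function $\omega$ have the following property. Every gap that meets $\{|x|\ge R\}$ lies in $\{|x|\ge2\}$, has $\Delta\le2$, and satisfies
\begin{equation}\label{gap}
2x^2(1-\Delta)\ge\omega(|x|)\qquad\text{at its points with }|x|\ge R .
\end{equation}

Let $W$ and $w$ be smooth even real functions with $W>0$ and $W''>0$. Write
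\[
W=e^{2A},\qquad W''=e^{2B},\qquad\beta=B'',\qquad\varrho=w''/W'',
\]
and assume that $A'$, $B'$, $\varrho$, $w/W$ and all their derivatives grow at most polynomially. With an absolute constant $C_0$, to be fixed in the proof, put
\begin{align*}
V&=\Bigl(\omega+\frac{\hbar^2}2A''-\frac{3\hbar^2}{4y^2}\Bigr)W-w,\\
U&=\frac{\hbar^2}4(2y^2\beta-1)W''+(yw)'-C_0\bigl(\beta^2+|\beta''|+\varrho^2+|\varrho''|\bigr)W''.
\end{align*}

\begin{proposition}\label{P2}
Let $f$ be a Schwartz function with $f|_\Lambda=0$ and $\widehat f|_M=0$. Suppose either that $W$ grows at most polynomially, or that $|f|+|\widehat f|=O(e^{-c_0|x|})$ and $W=O(e^{c_0|y|/4})$ for some $c_0>0$. If $U\ge0$ and $V\ge0$ on $[R,\infty)$, then
\[
\int_{|x|\ge R}V(|x|)\bigl(|f|^2+|\widehat f|^2\bigr)\,dx\le 2\|f\|_2^2\,\max_{[0,R]}\bigl(|U|+|w|+(y^2+|A''|)W\bigr)\cdot 2 .
\]
\end{proposition}

\subsection{The Wigner distribution}

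Let
\[
\mathcal W(x,\xi)=\int f(x+\tfrac s2)\overline{f(x-\tfrac s2)}\,e^{-2\pi is\xi}\,ds,\qquad\langle F\rangle=\iint F\,\mathcal W\,dx\,d\xi .
\]
We recall the standard properties \cite[Ch.~1, 4]{F}. The function $\mathcal W$ is a Schwartz function, and
\[
\int\xi^j\,\mathcal W(x,\xi)\,d\xi=\Bigl(\frac\hbar{2i}\Bigr)^j\partial_s^j\bigl[f(x+s)\overline{f(x-s)}\bigr]_{s=0}.
\]
The Wigner distribution of $\widehat f$ is $\mathcal W(-\xi,x)$. More generally, after any linear change of variables of determinant $1$, $\mathcal W$ becomes the Wigner distribution of a Schwartz function with the same $L^2$ norm.

We need the moments with a weight. If $E$ is smooth and real and $g=e^Ef$, then
\[
e^{2E(y)}f(y+s)\overline{f(y-s)}=g(y+s)\overline{g(y-s)}\,\exp\bigl(-E''s^2-\tfrac1{12}E''''s^4+O(s^6)\bigr).
\]
So the derivatives $m_j$ of the left-hand side at $s=0$ are
\begin{equation}\label{mom}
m_0=|g|^2,\quad m_2=G_2-2E''|g|^2,\quad m_4=G_4-12E''G_2+(12E''^2-2E'''')|g|^2,
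\end{equation}
where $G_2=4\Re(g''\bar g)-(|g|^2)''$ and $\int G_4=16\int|g''|^2$.

Under the second hypothesis of Proposition~\ref{P2}, $|\mathcal W|\le Ce^{-c_0\max(|x|,|\xi|)}$. Hence the transformed functions used below are $O(e^{-c_0|y|/4})$. Their derivatives are bounded, and so decay at any smaller exponential rate. Under either hypothesis, therefore, all the integrals below converge absolutely, and integration by parts produces no boundary terms at infinity.

\subsection{Proof of Proposition~\ref{P2}}

Put $Q=x^2-\xi^2$. We bound the quantity
\[
\mathcal I=\bigl\langle Q\,(W(x)-W(\xi))+w(x)+w(\xi)\bigr\rangle
\]
from above using the zeros, and from below without using them.

\medskip\noindent{\em The upper bound.}
By~\eqref{mom} with $g=e^Af$,
\[
-\langle QW(x)\rangle=\int\hbar^2|g'|^2+\bigl(\tfrac12\hbar^2A''-x^2\bigr)|g|^2\,dx .
\]
On a gap $(\lambda,\lambda')\subset\R_+$, the function $u=x^{-1/2}\sin\bigl(\pi(x^2-\lambda^2)/\Delta\bigr)$ is positive, and $-u''/u=4\pi^2x^2/\Delta^2-3/(4x^2)$. Since $g$ vanishes at the endpoints, expanding $\int|g'-gu'/u|^2\ge0$ gives
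\[
\hbar^2\int_\lambda^{\lambda'}|g'|^2\ge\int_\lambda^{\lambda'}\Bigl(\frac{x^2}{\Delta^2}-\frac{3\hbar^2}{4x^2}\Bigr)|g|^2 .
\]
The same holds on $\R_-$. We use this inequality on the gaps that meet $\{|x|\ge R\}$, where the coefficient is positive, and we discard $|g'|^2$ on the other gaps. Since $\Delta^{-2}-1\ge2(1-\Delta)$, condition~\eqref{gap} yields
\[
-\langle QW(x)+w(x)\rangle\ge\int_{|x|\ge R}V(|x|)|f|^2-\|f\|_2^2\max_{[0,R]}\bigl(|w|+(y^2+|A''|)W\bigr).
\]
Adding the same inequality for $\widehat f$, we obtain
\begin{equation}\label{upper}
\int_{|x|\ge R}V(|x|)\bigl(|f|^2+|\widehat f|^2\bigr)\le-\mathcal I+2\|f\|_2^2\max_{[0,R]}\bigl(|w|+(y^2+|A''|)W\bigr).
\end{equation}

\medskip\noindent{\em The lower bound.}
For $\sigma,\tau\in[-1,1]$ put
\[
y=\tfrac12\bigl(\sigma(x+\xi)+\tau(x-\xi)\bigr),\qquad\eta=\tfrac12\bigl(\sigma(x+\xi)-\tau(x-\xi)\bigr),\qquad J=\sigma\tau .
\]
Then $y^2-\eta^2=JQ$, and the map $(x,\xi)\mapsto(y,\eta)$ has determinant $J$. At the corners of the square $[-1,1]^2$, $y$ takes the values $\pm x$ and $\pm\xi$. Integrating $\partial_\sigma\partial_\tau\bigl[QW(y)+\sigma\tau w(y)\bigr]$ over the square gives the identity
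\begin{multline}\label{square}
Q\,(W(x)-W(\xi))+w(x)+w(\xi)\\
=\frac12\iint_{[-1,1]^2}\Bigl[\frac{Q^2W''(y)+JQw''(y)}4+w(y)+yw'(y)\Bigr]\,d\sigma\,d\tau .
\end{multline}

Fix $\sigma$ and $\tau$ with $J\ne0$. In the variables $(y,\eta/J)$, $\mathcal W$ is the Wigner distribution of some function $f_*$ with $\|f_*\|_2=\|f\|_2$. Put
\[
g=e^Bf_*,\qquad\kappa=J\hbar,\qquad Pg=y^2g+\kappa^2g''.
\]
We apply~\eqref{mom} to $f_*$ with $E=B$, integrate by parts, and substitute $\kappa^2g''=Pg-y^2g$. This gives
\begin{align*}
J^2\langle Q^2W''(y)\rangle&=\int y^4m_0+\tfrac12\kappa^2y^2m_2+\tfrac1{16}\kappa^4m_4\\
&=\int|Pg|^2-3\kappa^2\beta\Re(\bar g\,Pg)+\bigl[\kappa^2(2y^2\beta-1)+\kappa^4(\tfrac34\beta^2+\tfrac58\beta'')\bigr]|g|^2
\end{align*}
and
\[
\langle JQw''(y)\rangle=\int\varrho\,\bigl(y^2m_0+\tfrac14\kappa^2m_2\bigr)=\int\varrho\Re(\bar g\,Pg)-\kappa^2\bigl(\tfrac14\varrho''+\tfrac12\varrho\beta\bigr)|g|^2 .
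\]
Divide the first formula by $J^2\le1$ and add the second. The terms that contain $Pg$ are
\[
J^{-2}|Pg|^2+(\varrho-3\hbar^2\beta)\Re(\bar g\,Pg)\ge-\tfrac14(\varrho-3\hbar^2\beta)^2|g|^2 .
\]
Recall that $|g|^2=W''|f_*|^2$. With a suitable absolute constant $C_0$, the average $\langle\cdot\rangle$ of the bracket in~\eqref{square} is therefore at least
\[
\int U|f_*|^2\,dy\ge-\|f\|_2^2\max_{[0,R]}|U|,
\]
because $U$ is even and non-negative on $[R,\infty)$. Thus $\mathcal I\ge-2\|f\|_2^2\max_{[0,R]}|U|$. Together with~\eqref{upper}, this proves the proposition. \hfill$\Box$

\section{Critical pairs}

\subsection{Uniqueness when the series diverges}

Let $\Lambda$ and $M$ have a regular margin $\eps$ with $\sum\eps(n)=\infty$, and let $f$ be a Schwartz function with $f|_\Lambda=0$ and $\widehat f|_M=0$. Condition~\eqref{gap} holds with $\omega(y)=2y^2\eps(y^2)$ and any large $R$. We shall use a weight that grows like $e^{2\alpha|y|}$ up to a distant point $N$. Beyond $N$, the divergence of the series lets us reduce its growth to a polynomial one.

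\medskip\noindent{\em Smoothing the margin.}
Since $\eps$ is monotone, $\sum\min(\eps(n),1/n)=\infty$. Convolve $\min(1,y^2\eps(y^2))$, as a function of $\log y$, with a smooth probability density $\zeta$ supported in $[0,1]$, and multiply the result by a small constant. We get a function $\omega_1$ such that, for large $y$,
\[
2\omega_1\le\omega,\qquad 4C_0\omega_1^2\le\tfrac14\hbar^2,\qquad|\omega_1^{(j)}|\le C_j\,\omega_1y^{-j}.
\]
Moreover, $y^{1/2}\omega_1$ is non-decreasing for large $y$, and $\int^\infty\omega_1\,dy/y=\infty$. Extend $\omega_1$ to a smooth positive even function on $\R$.

\medskip\noindent{\em The slope.}
Let $\alpha$ be large, $c$ small, and $N$ large in terms of $\alpha$. Put $\theta(s)=-\log\alpha$ for $s\le\log N$, and continue $\theta$ by the equation
\[
\theta'=\min\bigl(1,\ c\,\omega_1(e^s)e^{2\theta}\bigr).
\]
As long as $\theta'<1$, we have $(e^{-2\theta})'=-2c\,\omega_1(e^s)$. This cannot continue forever, because $\int^\infty\omega_1(e^s)\,ds=\infty$. Once $\theta'=1$, it remains so, because $y^{1/2}\omega_1$ is non-decreasing. Put $b(y)=\exp\bigl(-(\theta*\zeta)(\log y)\bigr)$. Then $b=\alpha$ for $y\le N$, $b$ is non-increasing, and $yb$ is non-decreasing and eventually constant. Also
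\begin{equation}\label{slope}
|b^{(j)}|\le C_j\,b\,y^{-j},\qquad y|bb'|\le Cc\,\omega_1 .
\end{equation}
Here and below, the constants do not depend on $\alpha$, $c$ or $N$.

\medskip\noindent{\em The weights.}
Let $\rho$ be a smooth even function with $\rho(y)=|y|$ for $|y|\ge1$ and $\rho''>0$ on $(-1,1)$. Define an even function $A$ by
\[
A(y)=\alpha\rho(y)-\log(1+y^2)\quad(|y|\le N),\qquad A'(y)=b(y)-\frac{2y}{1+y^2}\quad(y\ge1).
\]
Put $W=e^{2A}$ and $w=\omega_1W$. The function $W$ grows polynomially. For large $\alpha$, the ratio $W''/W=4A'^2+2A''$ is at least $1$ on $[0,1]$, and it equals $4b^2(1+O(1/(yb)))$ for $y\ge1$, where $yb\ge\alpha$. So $W''>0$. We have $\beta=A''+\frac12(\log(W''/W))''$, and for large $y$
\[
(yw)'\ge2yA'w\ge yb\,\omega_1W,\qquad|\varrho|\le2\omega_1,\qquad\varrho''=O(y^{-2}).
\]

For $R\le y\le N$, we have
\[
A''=2y^{-2}+O(y^{-4}),\qquad\beta=2y^{-2}+O(y^{-3}),\qquad\beta''=O(y^{-4}).
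\]
Thus $2y^2\beta-1=3+O(1/y)$, while $C_0\varrho^2\le\hbar^2/4$. It follows that $U\ge0$ and $V\ge\frac12\omega_1W$ on $[R,N]$, for some $R$ \emph{independent of $\alpha$, $c$ and $N$}.

For $y\ge N$, we have $A''=O(\alpha/y)$ and $\beta=b'+O(y^{-2})$, and $\beta^2+|\beta''|\le1$ if $N$ is large. By~\eqref{slope},
\[
U\ge\bigl[yb\,\omega_1-C(y^2|b'|+1)b^2\bigr]W\ge yb\,\bigl[\omega_1-C'c\,\omega_1-C\alpha/y\bigr]W .
\]
Fix $c$ with $C'c\le\frac12$. Since $y\omega_1\to\infty$, we get $U\ge0$ and $V\ge\frac12\omega_1W$ on $[N,\infty)$ as well, once $N$ is large enough in terms of $\alpha$.

\medskip\noindent{\em Conclusion.}
On $[0,R]$, the quantity under the maximum in Proposition~\ref{P2} is at most $C\alpha^Ce^{2\alpha R}$. Applying the proposition and letting $N\to\infty$, we obtain
\[
\int_{|x|\ge R}\frac{\omega_1(x)\,e^{2\alpha|x|}}{(1+x^2)^2}\bigl(|f|^2+|\widehat f|^2\bigr)\,dx\le C\alpha^Ce^{2\alpha R}\|f\|_2^2 .
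\]
Letting $\alpha\to\infty$, we see that both $f$ and $\widehat f$ are supported in $[-R,R]$. Hence $f=0$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{T4}}

We approximate the nodes by sequences that end in square roots of integers, and use Proposition~\ref{P2} to pass to the limit.

\medskip\noindent{\em The Radchenko--Viazovska functions.}
By \cite[Sections~3, 4 and Proposition~1]{RV}, there are even Schwartz functions $b_m^+=\widehat{b_m^+}$, $m\ge0$, with $b_m^+(\sqrt n)=\delta_{mn}$ for $n\ge1$ and $b_0^+(0)=1$. They have the form
\[
b_m^+(x)=\frac12\int_{-1}^1\Theta(z)^3F_m(z)\,e^{i\pi x^2z}\,dz,\qquad\Theta(z)=\sum_{n\in\Z}e^{i\pi n^2z}.
\]
The integral is over the upper unit semicircle, and $F_m$ is bounded on it. The transformation law of $\Theta$ gives $|\Theta(z)|^3\le Ce^{-c/\Im z}$ on the semicircle. Hence
\[
|b_m^+(x)|\le C_m\sup_{s>0}e^{-c/s-\pi x^2s}=C_me^{-c_0|x|},
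\]
where $c_0>0$ does not depend on $m$.

\medskip\noindent{\em The approximating sets.}
Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For a large integer $N$, put $h_N(t)=1+(h(t)-1)\chi(t/N)$. The functions $h_N$ satisfy the assumptions on $h$ uniformly in $N$. Let $\Lambda_N$ consist of the points $\pm\lambda_n$ for $n\le N$ and $\pm\sqrt{n+h_N(n)}$ for $n>N$.

For $n\ge2N$ these points are $\pm\sqrt{n+1}$, where $b_1^+,\dots,b_{2N}^+$ all vanish. Only $2N-1$ other positive points remain. So some linear combination $f_N$ of these $2N$ independent functions vanishes on $\Lambda_N$ and has $\|f_N\|_2=1$. It satisfies $\widehat{f_N}=f_N$.

\medskip\noindent{\em A uniform bound.}
In what follows, $\delta>0$ is arbitrarily small, and all $O$-estimates are uniform in $N$. Put $\mathsf h(y)=h_N(y^2)$. On a distant gap of $\Lambda_N$, we have $\Delta=1+h_N'(x^2)+O(|x|^{\delta-4})$. So \eqref{gap} holds with $\omega=-y\mathsf h'-C/y$. Let $a_0=c_0/8$. For large $y$ define $a(y)>0$ and the weights by
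\[
\hbar^2a^2=\hbar^2a_0^2+2(\mathsf h-1)-6y^{-1/2},\qquad A'=a,\qquad w=-(y\mathsf h'+y^{-1/2})W .
\]
Then $a\ge a_0/2$ and $a^{(j)}=O(y^{\delta-j})$. Consequently,
\[
W''=(4a^2+O(y^{\delta-1}))W,\qquad\beta=a'+O(y^{\delta-2}),\qquad\beta^2+|\beta''|+\varrho^2+|\varrho''|=O(y^\delta).
\]
Substituting these into the definitions of $V$ and $U$, we find
\begin{align*}
V/W&=y^{-1/2}+O(y^{\delta-1}),\\
U/W&=ay^2\bigl[\hbar^2(a^2)'-2\mathsf h'-2y^{-3/2}\bigr]+O(y^\delta)=ay^{1/2}+O(y^\delta).
\end{align*}
Thus $U\ge0$ and $V\ge\frac12y^{-1/2}W$ on $[R,\infty)$, with $R$ independent of $N$.

Normalize $W(R)=1$, and extend $W$ and $w$ from $[R,\infty)$ to smooth even functions with $W>0$ and $W''>0$. This is possible because $W$, $W'$ and $W''$ are positive at $R$. For $N>R^2$, the extension to $[-R,R]$ can be taken independent of $N$. For $y^2\ge2N$ we have $a\le a_0$, so each of these weights grows no faster than a multiple of $e^{c_0|y|/4}$. Therefore Proposition~\ref{P2} applies to $f_N$. Since $W\ge e^{a_0(y-R)}$ on $[R,\infty)$, it gives
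\[
\sup_N\int_\R e^{a_0|x|/2}|f_N(x)|^2\,dx<\infty .
\]

\medskip\noindent{\em Passing to the limit.}
As $\widehat{f_N}=f_N$, this bound shows that a subsequence of $(f_N)$ converges both in $L^2$ and uniformly. The limit $f$ has norm $1$, satisfies $\widehat f=f$, and obeys the same bound. Hence it is a Schwartz function. It vanishes at each point $\pm\lambda_n$, because that point lies in $\Lambda_N$ for all large $N$. \hfill$\Box$

\subsection{Completing the proof of Theorem~\ref{T3}}

Suppose that $\eps$ is regular and $\sum\eps(n)<\infty$. Then $\eps(t)=O(1/t)$ by monotonicity. The function $\widetilde\eps(t)=\int\eps(te^{-s})\zeta(s)\,ds$ is smooth and integrable at infinity, and it satisfies $\widetilde\eps\ge\eps$ and $\widetilde\eps^{\,(j)}=O(t^{-1-j})$. Apply Theorem~\ref{T4} with $h(t)=1+\int_t^\infty\widetilde\eps$ for large $t$. Since $\lambda_n^2\ge n+1$ for large $n$, we have
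\[
\lambda_{n+1}^2-\lambda_n^2=1-\int_n^{n+1}\widetilde\eps\le1-\eps(n+1)\le1-\eps(\lambda_n^2).
\]
So $\Lambda=M=\{\pm\lambda_n\}$ is a {\sf NUP} with margin $\eps$. \hfill$\Box$

\end{document}
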